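\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Construction}[theorem]{Construction}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\Rp}{\mathcal{R}^{+}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Ah}{\widehat{A}}
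\newcommand{\op}{\mathrm{op}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\KO}{KO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\inddiff}{ind-diff}

\title{Fibrewise Positive Scalar Curvature and Modular Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bundles of closed oriented manifolds of dimension $d\geq 16$ that are trivial near a $2$-skeleton of the fibre, and we determine when some multiple of such a bundle has a fibrewise metric of positive scalar curvature. The fundamental group of the fibre and the dimension of the base are arbitrary. We also show that the index difference detects every rational homotopy class of positive scalar curvature metrics on $S^{d}$ that comes from the Madsen--Tillmann spectrum. The main step is a vanishing theorem for modular symbols of a congruence subgroup of $\SL_{3}(\Z)$.
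\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{section: introduction}

Fix a closed, connected, oriented manifold $M$ of dimension $d$ with fundamental group $\pi$, and let $p\colon E\to X$ be a smooth bundle with fibre $M$ over a finite complex. We ask whether $E$ has a fibrewise metric of positive scalar curvature (psc). Equivalently, we ask for a section of the associated bundle whose fibre is the space $\Rp(M)$ of psc metrics.

Our answer is a rational one, so we need to say what a multiple of a bundle is. Let $K\subset M$ be a codimension zero submanifold of the form $K'\times[-1,1]$, where $K'$ is compact with handles of index $\leq 2$, and suppose that $K\hookrightarrow M$ is $2$-connected. One can take a neighbourhood of a $2$-skeleton, or a disk if $M$ is $2$-connected. We call $E$ \emph{$K$-trivial} if its structure group fixes $K$ pointwise. Inside $K$ choose two disjoint smaller copies $K_{-}$ and $K_{+}$ of $K$ that are exchanged by the reflection of $[-1,1]$. Deleting their interiors turns $E$ into a bundle $E_{0}$ of cobordisms from $\partial K$ to itself. We define $E^{\#r}$ by composing $r$ copies of $E_{0}$ and filling in the two ends. When $K$ is a disk this is the $r$-fold fibrewise connected sum.

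The classifying map $X\times K\to B\pi$ extends, uniquely up to homotopy, to a map $u\colon E\to B\pi$. For $s\geq 0$ and $a\in H^{*}(B\pi;\Q)$ we set
$$
\Ah_{s}(E;a)\;=\;p_{!}\big(\Ah_{s}(T_{v}E)\cup u^{*}a\big)\;\in\;H^{*}(X;\Q),
$$
where $T_{v}E$ is the vertical tangent bundle and $\Ah_{s}$ is the component of degree $4s$ of the $\Ah$-class. Our main result is the following.

\begin{thmA}
Let $d\geq 16$ and let $E\to X$ be a $K$-trivial bundle with fibre $M$ over a finite complex of any dimension.
\begin{enumerate}\itemsep.1cm
\item[(i)] Suppose that the universal cover of $M$ is spin. Then $E^{\#r}$ has a fibrewise psc metric for some $r\geq 1$ if and only if $\Ah_{s}(E;a)=0$ for all $s$ and $a$.
\item[(ii)] Suppose that the universal cover of $M$ is not spin. Then $E^{\#r}$ has a fibrewise psc metric for some $r\geq 1$ if and only if $\Ah_{0}(E;a)=0$ for all $a$.
\end{enumerate}
\end{thmA}

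For simply connected $M$, the condition in (i) says that the family index in $\KO^{-d}(X)$ is a torsion class, and the condition in (ii) always holds.

When $X$ is a point the theorem is known. It is due to Gromov and Lawson \cite{GL 80} for simply connected $M$, and Stolz \cite{S 92} later removed the need for a multiple. For general $\pi$, sufficiency comes from the work of Jung and Stolz (see \cite{RS 01}). Necessity was proved recently, in case (ii) by OpenAI \cite{OAI 26} and in case (i) by Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ 26}. Necessity over any base follows quickly from these two papers. What we prove here is sufficiency, and that proof does not use them.

The same argument bears on the homotopy type of the space of psc metrics. Botvinnik, Ebert and Randal-Williams \cite{BERW 17} showed that Hitchin's index difference is rationally surjective by mapping an infinite loop space of a Madsen--Tillmann spectrum into $\Rp(M)$. Perlmutter \cite{P 17} gave a Morse-theoretic construction that includes dimension five, and asked whether his map carries further information. We use a third construction, due to Ebert and Randal-Williams \cite{ERW 22}, which for $d\geq 6$ yields
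$$
\xymatrix{
\Omega^{\infty+1}\MT\Spin(d)\ar[r]^-{\rho} & \Rp(S^{d})\ar[rr]^-{\inddiff} && \Omega^{\infty+d+1}\KO .
}
$$
The homotopy groups of the left-hand space have unbounded rank, and those of the right-hand space have rank at most one. This leaves many candidates for classes in $\pi_{*}\Rp(S^{d})$ that the index does not see. All of them turn out to be torsion.

\begin{thmB}
Let $d\geq 16$ and $k\geq 1$. The index difference restricts to an isomorphism from the image of
$\rho_{*}\colon \pi_{k+1}\MT\Spin(d)\otimes\Q\to\pi_{k}\Rp(S^{d})\otimes\Q$
onto $\KO_{k+d+1}\otimes\Q$.
\end{thmB}

Recall the generalized Miller--Morita--Mumford classes $\kappa_{c}(E)=p_{!}\,c(T_{v}E)$, where $c\in H^{*}(BSO(d);\Q)$.

\begin{corC}
Let $d\geq 16$ be even. A polynomial in the classes $\kappa_{c}$ of positive degree vanishes on every bundle of closed spin $d$-manifolds with a fibrewise psc metric if and only if it lies in the ideal generated by the $\kappa_{\Ah_{s}}$, $4s>d$. No nonzero polynomial vanishes on every oriented bundle with a fibrewise psc metric.
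\end{corC}

The closest earlier results concern special bases. Frenck \cite{F 22} showed that the action of a diffeomorphism on $\Rp(M)$ is governed by the bordism class of its mapping torus. Ebert and Randal-Williams \cite[Theorem F]{ERW 22} showed that the orbit map of the diffeomorphism group has finite image on homotopy groups for certain manifolds without rational Pontryagin classes. Fibrewise psc metrics on particular bundles over spheres are constructed in \cite{BHSW 10} and \cite{L 26}.

\begin{remark}
We prove nothing about torsion obstructions, and we do not decide whether the index difference is injective on all of $\pi_{*}\Rp(S^{d})\otimes\Q$. We also do not treat the larger spectrum of \cite{P 17}. The bound $d\geq 16$ has not been optimized.
\end{remark}

\subsection{Outline of the methods}

Gromov and Lawson prove their theorem by exhibiting psc generators in a bordism ring. For families, bordism is replaced by the homotopy of the spectrum $\MT\theta_{d}$, and the fibre dimension $d$ stays fixed while the degree goes to infinity. A product of many generators is then no longer available, since its fibres would be too large.

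Our sources of psc bundles are bundles whose fibres are themselves fibred by small copies of $\CP^{1}$, $\CP^{3}$ or $\HP^{2}$ (or $\CP^{2}$, in the non-spin case). By the results of \cite{ERW 22} and \cite{GRW 17}, it is enough to find all characteristic classes that vanish on these. For $\CP^{3}$ this is a functional equation. With an unlimited number of variables, its solutions are given by the elliptic genus of Ochanine \cite{O 87}. We have to show that no further solutions appear when the number of variables is fixed. This comes down to one elementary assertion: \emph{a symmetric polynomial $f(x,y,z)$ that is odd in each variable and satisfies
\begin{equation}\label{equation: four term}
\sum_{i=0}^{3}f\big((u_{j}-u_{i})_{j\neq i}\big)\;=\;0
\end{equation}
is zero.}

In each degree, (\ref{equation: four term}) is a linear system with as many equations as unknowns. We read a solution as a modular symbol, and so as a class in $H^{2}$ of a congruence subgroup of $\SL_{3}(\Z)$. A Bochner argument shows that this class is determined by a cusp form for $\SL_{2}(\Z)$. If the cusp form were an eigenform, its Hecke eigenvalue at $2$ would be far too large.

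The idea of attacking a polynomial functional equation through the Voronoi complex of $\GL_{3}(\Z)$ is borrowed from Goncharov's work on multiple zeta values \cite{G 98}. Modular symbols in higher rank go back to Ash and Rudolph \cite{AR 79}, and they are related to fixed point data of group actions in \cite{KPT 23}.

\subsection{Organization}

Section \ref{section: preliminaries} collects the results on psc metrics that we quote. In Section \ref{section: thin} we prove the main technical result, Theorem \ref{theorem: lifting}, assuming a statement about characteristic classes. Section \ref{section: main proofs} deduces Theorems A and B and Corollary C. In Section \ref{section: elliptic} the statement about characteristic classes is reduced to equation (\ref{equation: four term}). That equation is solved in Sections \ref{section: symbols} and \ref{section: periods}. The Bochner argument is in Appendix \ref{section: bochner}.

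\section{Preliminary Constructions}\label{section: preliminaries}

Through Section \ref{section: elliptic}, cohomology has rational coefficients unless others are indicated.

\subsection{Tangential structures and Thom spectra}

Fix a finitely presented group $\pi$. We work with stable tangential structures $\theta\colon B\to BO$ of two types:
\begin{enumerate}\itemsep.1cm
\item[(I)] $B$ is the homotopy fibre of $w_{2}+w\colon BSO\times B\pi\to K(\Z/2,2)$, for some $w\in H^{2}(B\pi;\Z/2)$;
\item[(II)] $B=BSO\times B\pi$.
\end{enumerate}
A closed oriented manifold $M$ with fundamental group $\pi$ has a $\theta$-structure for which $M\to B$ is $2$-connected. Here $\theta$ is of type (I) if the universal cover is spin and of type (II) otherwise \cite{K 99}. The sum of a $\theta$-bundle with a spin bundle is again a $\theta$-bundle. In type (II) this also holds for the sum with an oriented bundle.

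Let $\theta_{d}\colon B(d)\to BO(d)$ be the restriction of $\theta$, and let $\MT\theta_{d}$ be the Thom spectrum of $-\theta_{d}^{*}\gamma^{d}$. We have $H^{*}(B(d))=H^{*}(BSO(d))\otimes H^{*}(B\pi)$. The Thom isomorphism identifies $H^{d+j}(B(d))$ with the dual of $\pi_{j}\MT\theta_{d}\otimes\Q$. A class $c\in H^{d+j}(B(d))$ thus determines primitive classes in $H^{j}(\Omega^{\infty}\MT\theta_{d})$ and $H^{j+1}(\Omega^{\infty-1}\MT\theta_{d})$, both denoted $\kappa_{c}$.

\begin{defn}
Let $\mathcal{A}\subset H^{*}(B(d))$ be the span of the classes $\Ah_{s}\otimes a$ in type (I), and of the classes $1\otimes a$ in type (II), where $s\geq0$ and $a\in H^{*}(B\pi)$.
\end{defn}

\subsection{Spaces of metrics}

For a cobordism $W\colon P_{0}\rightsquigarrow P_{1}$, let $\Rp(W)$ be the space of psc metrics that are products near the boundary. Let $\Rp(W)_{g_{0},g_{1}}$ be the subspace with boundary values $g_{0}$ and $g_{1}$. We write $g_{\mathrm{tor}}$ for a torpedo metric on a disk. We use Chernysh's theorems in the form proved in \cite{EF 21}; see also \cite[Section 2]{ERW 22}.

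\begin{theorem}\label{theorem: chernysh}
The restriction $\Rp(W)\to\Rp(\partial W)$ is a Serre fibration. Moreover, let $L\times D^{q}$, with $q\geq3$ and $L$ closed, be embedded with codimension zero in the interior of $W$. Let $g_{L}$ be a metric on $L$ such that $g_{L}+g_{\mathrm{tor}}$ is psc. Then the inclusion into $\Rp(W)_{g_{0},g_{1}}$ of the metrics that equal $g_{L}+g_{\mathrm{tor}}$ near $L\times D^{q}$ is a weak equivalence.
\end{theorem}

A metric $h\in\Rp(W)_{g_{0},g_{1}}$ is \emph{right stable} if the gluing map
$$
h\cup-\;\colon\;\Rp(W')_{g_{1},g_{2}}\longrightarrow\Rp(W\cup W')_{g_{0},g_{2}}
$$
is a weak equivalence for every $W'\colon P_{1}\rightsquigarrow P_{2}$ and every $g_{2}$. A superscript $\st$ denotes the subspace of right stable metrics. Product metrics on cylinders are right stable. If $h$ is right stable, then $h\cup h'$ is right stable exactly when $h'$ is. By the first part of Theorem \ref{theorem: chernysh}, right stability is preserved along paths in $\Rp(W)$, even if the boundary values move. The next result is contained in \cite[Theorems D and E]{ERW 19}.

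\begin{theorem}\label{theorem: stable metrics}
Let $\dim W\geq 6$ and suppose that $P_{1}\hookrightarrow W$ is $2$-connected. Then every $g_{0}\in\Rp(P_{0})$ extends to a right stable metric on $W$. If $W$ is a cylinder, the reflection of a right stable metric is right stable.
\end{theorem}

\subsection{Cobordism categories}

Let $\cC$ be the cobordism category whose objects are closed $(d-1)$-dimensional $\theta$-manifolds, and whose morphisms are the $\theta$-cobordisms $W\colon P_{0}\rightsquigarrow P_{1}$ with $P_{1}\hookrightarrow W$ $2$-connected. Let $\cP$ be the category in which, in addition, objects carry psc metrics and morphisms carry right stable ones. Let $\cC'\subset\cC$ and $\cP'\subset\cP$ be the full subcategories on the objects with $2$-connected structure map. For an object $P$ of $\cC'$, let $\mathcal{Q}(P)\subset\cP'$ be the subcategory lying over $P$ and the cylinders on $P$. In \cite{ERW 22} these five categories are called $\cC^{2}_{\theta}$, $\cP^{2,\mathrm{rst}}_{\theta}$, $\cC^{2,1}_{\theta}$, $\cP^{2,1,\mathrm{rst}}_{\theta}$ and $\mathcal{Q}(P)^{\mathrm{rst}}$. The following summarizes Section 1.2 of that paper, in particular Theorems C and D there.

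\begin{theorem}\label{theorem: ERW}
Let $d\geq 6$.
\begin{enumerate}\itemsep.1cm
\item[(a)] The maps $B\cC'\to B\cC\to\Omega^{\infty-1}\MT\theta_{d}$ and $B\cP'\to B\cP$ are weak equivalences.
\item[(b)] Disjoint union makes $B\cP\to B\cC$ into a map of special $\Gamma$-spaces.
\item[(c)] The natural map from $B\mathcal{Q}(P)$ to the homotopy fibre of $B\cP'\to B\cC'$ over $P$ is a weak equivalence.
\item[(d)] The natural map $\Rp([0,1]\times P)^{\st}_{g,g}\to\Omega_{g}B\mathcal{Q}(P)$ is a weak equivalence.
\end{enumerate}
\end{theorem}

Looping the fibre transport of (c) gives
$$
\rho\colon\Omega^{\infty+1}\MT\theta_{d}\longrightarrow\Rp([0,1]\times P)^{\st}_{g,g}.
$$
For $B=B\Spin$ and the round sphere $P=S^{d-1}$, Theorem \ref{theorem: chernysh} identifies the target with a union of components of $\Rp(S^{d})$. This is the map of Theorem B. By \cite[Section 8]{ERW 22}, the composite $\inddiff\circ\rho$ is given on rational homotopy groups by a nonzero multiple of evaluation on the $\Ah$-class.

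\section{Bundles with Small Homogeneous Fibres}\label{section: thin}

\subsection{The main technical result}

\begin{theorem}\label{theorem: lifting}
Let $d\geq 16$ and $j\geq 0$. Every element of $\pi_{j}\MT\theta_{d}\otimes\Q$ that is annihilated by $\mathcal{A}$ lies in the image of
$$
\pi_{j+1}(B\cP,\emptyset)\otimes\Q\longrightarrow\pi_{j+1}(B\cC,\emptyset)\otimes\Q=\pi_{j}\MT\theta_{d}\otimes\Q .
$$
\end{theorem}

We will use the following pairs $(F,G)$ of a manifold and a compact simply connected group acting on it:
\begin{equation}\label{equation: pairs}
(\CP^{1},\SU(2)),\qquad(\CP^{3},\SU(4)),\qquad(\HP^{2},1),\qquad\text{and, in type (II) only,}\quad(\CP^{2},1).
\end{equation}
Each $F$ has a $G$-invariant psc metric $g_{F}$, and the first three have $G$-equivariant spin structures. Let $T_{F}$ be the vertical tangent bundle of $EG\times_{G}F\to BG$. For $c\in H^{*}(BSO(2n))$ and $m=2n-\dim F$, integration over $F$ defines
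$$
c_{F}\;=\;\int_{F}c(T_{F}\oplus\gamma^{m})\;\in\;H^{*}(BSO(m)\times BG).
$$
The same formula defines $c_{F}\in H^{*}(B(m)\times BG)$ for $c\in H^{*}(B(2n))$.

\begin{theorem}\label{theorem: classes}
Let $n\geq 6$ and let $c\in H^{*}(BSO(2n))$ be homogeneous. If $c_{F}=0$ for the first three pairs in (\ref{equation: pairs}), then $c$ is a multiple of some $\Ah_{s}$. If $c_{F}=0$ for all four pairs, then $c$ is a constant.
\end{theorem}

The proof of Theorem \ref{theorem: classes} begins in Section \ref{section: elliptic}. In this section we show that it implies Theorem \ref{theorem: lifting}.

\subsection{Right stability of connection metrics}

\begin{Construction}
Let $W$ be a cobordism with a principal $G$-bundle, and let $F_{W}\to W$ be the associated $F$-bundle. By a \emph{datum} on $W$ we mean a metric and a connection, both of product form near the boundary. A datum and a number $t>0$ determine a metric $h_{t}$ on $F_{W}$ for which the projection is a Riemannian submersion with totally geodesic fibres $(F,tg_{F})$. By O'Neill's formulas, $h_{t}$ is psc for all small $t$, uniformly over any compact family of data.

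We call $W$ \emph{good} if $h_{t}$ is right stable for all small $t$. Any two data are joined by a path, so this does not depend on the datum. Cylinders are good, and so are composites of good cobordisms.
\end{Construction}

\begin{lemma}\label{lemma: good}
Let $W\colon\emptyset\rightsquigarrow\partial W$ have dimension $m\geq 8$, with $\partial W\hookrightarrow W$ $2$-connected. Suppose that there is a $2$-connected embedding $Q\times D^{m-4}\hookrightarrow\operatorname{Int}W$ over which the $G$-bundle is trivial, where $Q$ is a closed $4$-manifold. Then $W$ is good.
\end{lemma}

\begin{proof}
On $Q\times D^{m-4}$ take the trivial connection and a metric $g_{Q}+g_{\mathrm{tor}}$. Theorem \ref{theorem: chernysh} with $L=F\times Q$ says that this piece is good. Since $Q$ has codimension at least $4$, the rest of $W$ is a cobordism that is $2$-connected relative to both ends. By handle trading \cite{W 71} it is a composite of elementary cobordisms $T\colon P_{0}\rightsquigarrow P_{1}$ of indices $3\leq k\leq m-3$. It remains to show that such a $T$ is good.

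The double $T\cup T^{\op}$ is obtained from $[0,1]\times P_{0}$ by replacing a copy of $S^{k-1}\times D^{m-k+1}$ with $D^{k}\times S^{m-k}$. A trivialization of the $G$-bundle over the handle gives matching trivializations over these two regions. Choose data on the cylinder and on the double that agree outside these regions. On the regions themselves, use the trivial connection and the sum of a round metric and a torpedo metric.

Let $W'$ be any cobordism starting at $F_{P_{0}}$. Cutting and pasting identifies the psc metrics on $F_{[0,1]\times P_{0}}\cup W'$ that are standard over the first region with those on $F_{T\cup T^{\op}}\cup W'$ that are standard over the second. This identification commutes with the two gluing maps. Both $k$ and $m-k+1$ are at least $3$, so Theorem \ref{theorem: chernysh} applies with $L=F\times S^{k-1}$ and with $L=F\times S^{m-k}$. Since the cylinder is good, so is $T\cup T^{\op}$. The same reasoning applies to $T^{\op}\cup T$.

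Now let $W'$ start at $F_{P_{1}}$, and consider the gluing maps
$$
\Rp(W')\to\Rp(F_{T}\cup W')\to\Rp(F_{T^{\op}\cup T}\cup W')\to\Rp(F_{T\cup T^{\op}\cup T}\cup W'),
$$
with boundary values omitted from the notation. Both composites of two consecutive maps are weak equivalences. Hence all three maps are, and $T$ is good.
\end{proof}

This way of passing from a double to its halves is a familiar one; it appears for instance in \cite[Section 6]{P 17}.

\subsection{Proof of Theorem \ref{theorem: lifting}}

We need enough bundles whose fibres satisfy the hypotheses of Lemma \ref{lemma: good}. They are supplied by the following theorem of Galatius and Randal-Williams \cite[Theorem 1.5]{GRW 17}. Let $m$ be even, let $\theta'\colon B'\to BO(m)$ have connected total space, and let $P$ be a nonempty closed $(m-1)$-dimensional $\theta'$-manifold. Suppose that the moduli space of $\theta'$-nullbordisms of $P$ with $\frac{m}{2}$-connected structure map is nonempty. Then its mapping telescope under connected sum with $S^{m/2}\times S^{m/2}$ maps to $\Omega^{\infty}\MT\theta'$ by an acyclic map.

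\begin{proposition}\label{proposition: realization}
Let $m\geq 8$ be even, let $i\geq 0$, and let $b\in H^{m+i}(B(m)\times BG)$ be nonzero. There are a closed $4$-manifold $Q$, a closed connected oriented $i$-manifold $X$, and a bundle $Z\to X$ of closed $m$-dimensional $\theta$-manifolds with a principal $G$-bundle over $Z$, such that:
\begin{enumerate}\itemsep.1cm
\item[(i)] $Z$ contains a subbundle $X\times D$, where $D=Q\times D^{m-4}$, on which the $\theta$-structure is constant and the $G$-bundle is trivial. The inclusion of $D$ into each fibre is $2$-connected.
\item[(ii)] $\int_{Z}b\neq\int_{X\times(D^{\op}\cup D)}b$.
\item[(iii)] If $i>0$, the fibres are nullbordant as $\theta$-manifolds with $G$-bundle.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a finite connected subcomplex of $B\pi$ with fundamental group $\pi$, so large that $b$ is nonzero on the part $B'\subset B(m)\times BG$ lying over it. The space $B'$ has the homotopy type of a complex with finite skeleta. By surgery below the middle dimension \cite{K 99} there is a closed $4$-dimensional $\theta$-manifold $Q$ which, equipped with the trivial $G$-bundle, maps to $B'$ by a $2$-connected map. Here we use that $BG$ is $3$-connected. Put $P=\partial D$. Surgery in the interior of $D^{\op}$ gives a nullbordism $W_{0}$ of $P$ with $\frac{m}{2}$-connected structure map, so the quoted theorem applies.

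If $i>0$, the class $\kappa_{b}$ is nonzero on every component of $\Omega^{\infty}\MT\theta'$. It is therefore nonzero on the component of a stabilization of $W_{0}$ in the moduli space. By Thom's theorem it is detected there by a map from a closed connected oriented manifold $X$. Let $Z$ be the union of the resulting bundle with $X\times D$. The right-hand side of (ii) is zero, so (ii) and (iii) hold.

If $i=0$, then $\pi_{0}\MT\theta'$ is generated by differences of nullbordisms $W$ in the moduli space. Hence $\int_{W\cup D}b$ takes more than one value, and we choose $Z=W\cup D$ so that (ii) holds.

In both cases $Q\to B'$ is $2$-connected and the nullbordisms map to $B'$ by $4$-connected maps. This gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: lifting}, assuming Theorem \ref{theorem: classes}]
Let $c\in H^{d+j}(B(d))$ annihilate the image. We must show that $c\in\mathcal{A}$. The rational homology of a connected homotopy associative $H$-space is generated as an algebra by spherical classes. So a primitive cohomology class that vanishes on spherical classes is zero. It follows that $\kappa_{c}$ pulls back to zero on $\Omega B\cP$. By Theorem \ref{theorem: ERW}(b) it also pulls back to zero on the component of $\emptyset$ in $B\cP$.

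Write $d=2n$ or $d=2n+1$, and regard $c$ as a class on $B(2n)$ by restriction, which is injective. Fix a pair from (\ref{equation: pairs}) and put $m=2n-\dim F\geq 8$. We claim that $c_{F}=0$. Suppose not, and apply Proposition \ref{proposition: realization} to $b=c_{F}$. Choose fibrewise data on $Z$ that are constant on $X\times D$ and of product form near $X\times\partial D$, and take $t$ small.

\emph{The case $d=2n$.} Here $i=j$. Let $W$ be a fibre of $Z\setminus(X\times\operatorname{Int}D)$. The inclusion $\partial W\hookrightarrow W$ is $2$-connected, and a collar of $\partial W$ contains a copy of $D$, so Lemma \ref{lemma: good} applies. The pair $(F_{W},\partial F_{W})$ has the same relative homotopy groups as $(W,\partial W)$. We therefore have a family of morphisms $\emptyset\rightsquigarrow(F\times\partial D,h_{t})$ in $\cP$, parametrized by $X$. Returning to $\emptyset$ along the fixed morphism $F\times D^{\op}$ gives a map $X\to\Omega B\cP$. The value of $\kappa_{c}$ on it is
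$$
\int_{Z}c_{F}\;-\int_{X\times(D^{\op}\cup D)}c_{F}\;\neq\;0,
$$
which is a contradiction.

\emph{The case $d=2n+1$.} Here $i=j+1>0$. The bundle $(F_{Z},h_{t})\to X$ is a family of objects of $\cP$. It gives a map $X\to B\cP$ on which $\kappa_{c}$ takes the value $\int_{Z}c_{F}\neq 0$. A fibre of $Z$ has a nullbordism $W$. After surgery in the interior we may assume that $D\hookrightarrow W$, and hence $\partial W\hookrightarrow W$, is $2$-connected. By Lemma \ref{lemma: good}, $(F_{W},h_{t})$ is a morphism of $\cP$. Thus $X$ maps to the component of $\emptyset$, and again we have a contradiction.

This proves the claim. Write $c=\sum c_{\nu}\otimes a_{\nu}$ with homogeneous $c_{\nu}$ and linearly independent $a_{\nu}\in H^{*}(B\pi)$. Then $(c_{\nu})_{F}=0$ for every $\nu$ and every pair. Theorem \ref{theorem: classes} gives $c\in\mathcal{A}$.
\end{proof}

\section{Proofs of the Main Theorems}\label{section: main proofs}

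\subsection{Proof of Theorem A}

The following lemma is a variant of \cite[Theorem E]{ERW 22}.

\begin{lemma}\label{lemma: cartesian}
For every object $(P,g)$ of $\cP'$, the square
$$
\xymatrix{
\cP'\big((P,g),(P,g)\big)\ar[r]\ar[d] & \Omega_{(P,g)}B\cP'\ar[d]\\
\cC'(P,P)\ar[r] & \Omega_{P}B\cC'
}
$$
is homotopy cartesian.
\end{lemma}

\begin{proof}
The homotopy fibre of the left-hand map over $W$ is $\Rp(W)^{\st}_{g,g}$. By Theorem \ref{theorem: stable metrics} there is a right stable $h\in\Rp(W)_{g,g'}$ for some $g'$. Concatenation with $(W,h)$ and Theorem \ref{theorem: ERW}(c) identify the right-hand homotopy fibre with the space of paths from $g'$ to $g$ in $B\mathcal{Q}(P)$. If this space is empty, both fibres are empty.

Otherwise $g'$ and $g$ are joined by a zig-zag of right stable concordances. These can be reflected and composed, so we may assume that $g'=g$. Gluing with $h$ is then a weak equivalence $\Rp([0,1]\times P)^{\st}_{g,g}\to\Rp(W)^{\st}_{g,g}$. Under it, the map between the homotopy fibres becomes the equivalence of Theorem \ref{theorem: ERW}(d).
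\end{proof}

\begin{proof}[Proof of Theorem A]
Give $M$ a $2$-connected $\theta$-structure whose restriction to $K$ is pulled back from $K'$. The pair $(M,K)$ is $2$-connected and the fibre of $\theta$ has no homotopy above degree one. So the space of extensions of the structure from $K$ to $M$ is contractible, and $E$ is a bundle of $\theta$-manifolds. In both cases of the theorem, the stated condition says that $\kappa_{c}(E)=0$ for all $c\in\mathcal{A}$.

\emph{Sufficiency.} Put $P=\partial K$. This is an object of $\cC'$, and $K\colon\emptyset\rightsquigarrow P$ is a morphism of $\cC$. By Theorem \ref{theorem: stable metrics}, $K$ has a right stable metric $h_{K}$. Let $g$ be its boundary value. Deleting $K_{\pm}$ from $M$ changes neither $\pi_{1}$ nor $\pi_{2}$, so $E_{0}$ is classified by a map $X\to\cC'(P,P)$. Let $\alpha\colon X\to\Omega_{P}B\cC'$ be the induced map.

Conjugation by $(K,h_{K})$ identifies the right-hand column in Lemma \ref{lemma: cartesian} with the infinite loop map $\Omega B\cP\to\Omega B\cC$. For $c\in\mathcal{A}$, the class $\alpha^{*}\kappa_{c}$ differs from $\kappa_{c}(E)$ by the constant $\int_{K\cup K^{\op}}c$. This constant is zero, because a double bounds and $c$ is a stable class. Since $X$ is finite, there are compatible isomorphisms
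$$
[X,\Omega B\cP]\otimes\Q\cong\bigoplus_{j\geq0}H^{j}(X;\pi_{j+1}B\cP\otimes\Q),\qquad
[X,\Omega B\cC]\otimes\Q\cong\bigoplus_{j\geq0}H^{j}(X;\pi_{j}\MT\theta_{d}\otimes\Q).
$$
The components of $\alpha$ take values in the annihilator of $\mathcal{A}$. By Theorem \ref{theorem: lifting}, $r\alpha$ lifts to $\Omega B\cP$ for some $r\geq 1$. Now $r\alpha$ is the map induced by the $r$-fold composite of $E_{0}$. By Lemma \ref{lemma: cartesian} this composite has a fibrewise psc metric equal to $g$ at both ends. Filling in the ends with $h_{K}$ gives a fibrewise psc metric on $E^{\#r}$.

\emph{Necessity.} The bundle $E^{\#r}$ is fibrewise $\theta$-cobordant to $r$ disjoint copies of $E$, so $\kappa_{c}(E^{\#r})=r\kappa_{c}(E)$ for $c\in\mathcal{A}$. The group $H_{*}(X;\Q)$ is spanned by maps from closed, connected, stably parallelizable manifolds $S$. Let $E_{S}$ be the total space of the pullback of $E^{\#r}$ to such an $S$. Shrinking the fibres gives a psc metric on $E_{S}$, and
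$$
r\,\big\langle\Ah_{s}(E;a),[S]\big\rangle\;=\;\pm\big\langle\Ah_{s}(TE_{S})\cup u^{*}a,[E_{S}]\big\rangle .
$$
The map $u$ factors through $B\pi_{1}(E_{S})$. By \cite[Theorem 1.1]{OAI 26}, the rational fundamental class of a closed oriented psc manifold maps to zero in the homology of its fundamental group. So the right-hand side vanishes for $s=0$. In case (i) the universal cover of $E_{S}$ is spin. By \cite[Theorem 1.1]{MWXYZ 26} all higher $\Ah$-genera of such a psc manifold are zero, so the right-hand side vanishes for every $s$.
\end{proof}

\subsection{Proofs of Theorem B and Corollary C}

\begin{proof}[Proof of Theorem B]
By the definition of $\rho$, the map $\rho_{*}$ vanishes on the image of $\pi_{k+2}B\cP$. By Theorem \ref{theorem: lifting}, the rational kernel of $\rho_{*}$ therefore contains the kernel of the $\Ah$-class, which is the rational kernel of $\inddiff_{*}\circ\rho_{*}$. So $\inddiff_{*}$ is injective on the image of $\rho_{*}$. It is surjective because every $\Ah_{s}$ is nonzero in $H^{*}(B\Spin(d))$.
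\end{proof}

\begin{proof}[Proof of Corollary C]
Take $\pi=1$. Let $\Lambda$ be the polynomial Hopf algebra generated by the primitive classes $\kappa_{c}$ of positive degree. Let $I\subset\Lambda$ be the ideal of classes that vanish on all psc bundles, and let $I_{0}$ be the ideal generated by the $\kappa_{c}$ with $c\in\mathcal{A}$. The Lichnerowicz formula and the family index theorem give $I_{0}\subset I$. Disjoint unions of psc bundles over products of bases show that $I$ is a Hopf ideal.

If $c\notin\mathcal{A}$, then some $c_{F}$ is nonzero by Theorem \ref{theorem: classes}. Hence $\kappa_{c}$ is nonzero on a psc bundle $F_{Z}\to X$ obtained from Proposition \ref{proposition: realization}. Thus $\Lambda/I_{0}\to\Lambda/I$ is injective on primitives, and so it is injective.
\end{proof}

\section{The Elliptic Genus in a Fixed Dimension}\label{section: elliptic}

In this section we deduce Theorem \ref{theorem: classes} from the following result.

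\begin{theorem}\label{theorem: four term}
Let $f\in\C[x,y,z]$ be symmetric and odd in each variable. If $f$ satisfies (\ref{equation: four term}), then $f=0$.
\end{theorem}

We write classes in $H^{*}(BSO(2n))$ as polynomials in the Chern roots $x_{1},\dots,x_{n}$. Let $C_{n,s}$ be the space of symmetric polynomials that are homogeneous of degree $s$ in $x_{1}^{2},\dots,x_{n}^{2}$. For $c\in C_{n,s}$ and $n\geq3$, the localization formula shows that $c_{\CP^{3}}=0$ is equivalent to
\begin{equation}\label{equation: CP3}
\sum_{i=0}^{3}\frac{c\big((u_{j}-u_{i})_{j\neq i},\,x_{4},\dots,x_{n}\big)}{\prod_{j\neq i}(u_{j}-u_{i})}\;=\;0 .
\end{equation}

Let $\mathsf{s}(x)$ be the power series inverse to $\int_{0}^{y}(1-2\delta v^{2}+\varepsilon v^{4})^{-1/2}dv$. The multiplicative class $\prod_{i}x_{i}/\mathsf{s}(x_{i})$ defines the elliptic genus. Its part of degree $4s$ has coefficients in the space $R_{s}\subset\Q[\delta,\varepsilon]$ spanned by the $\delta^{a}\varepsilon^{b}$ with $a+2b=s$. We need three standard facts \cite{O 87}, \cite{HBJ 92}.
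\begin{itemize}\itemsep.1cm
\item The genus takes the value $\delta$ on $\CP^{2}$ and the value $\varepsilon$ on $\HP^{2}$.
\item At $(\delta,\varepsilon)=(-\frac18,0)$ the multiplicative class is the $\Ah$-class.
\item We have $\sum_{i=0}^{3}\prod_{j\neq i}\mathsf{s}(u_{j}-u_{i})^{-1}=0$.
\end{itemize}
Applying a linear functional $\lambda\in R_{s}^{*}$ to the coefficients gives a class $c_{\lambda}\in C_{n,s}$ for every $n$. By the third fact it satisfies (\ref{equation: CP3}).

\begin{proposition}\label{proposition: elliptic}
The map $R_{s}^{*}\to C_{n,s}$, $\lambda\mapsto c_{\lambda}$, is injective for $n\geq 2$. For $n\geq 3$ its image is the space of all solutions of (\ref{equation: CP3}).
\end{proposition}

\begin{proof}
Let $n\geq 3$ and let $c$ be a solution that vanishes at $x_{n}=0$. Then $c$ is divisible by $x_{1}^{2}\cdots x_{n}^{2}$. Expand $c/(x_{1}x_{2}x_{3})$ in powers of $x_{4},\dots,x_{n}$. Each coefficient satisfies the hypotheses of Theorem \ref{theorem: four term}, so $c=0$. For $n\geq4$, setting $x_{n}=0$ takes solutions to solutions. By induction, a solution is determined by its image in $C_{2,s}$.

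For $n\geq s$ we have $C_{n,s}=H^{4s}(BSO)$. For such $n$ the map $\lambda\mapsto c_{\lambda}$ is injective, because the genus is onto $R_{s}$. By the previous paragraph $R_{s}^{*}\to C_{2,s}$ is injective. Both spaces have dimension $\lfloor s/2\rfloor+1$, so this map is bijective. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: classes}, assuming Theorem \ref{theorem: four term}]
Write $c=c'+x_{1}\cdots x_{n}\,c''$, where $c'$ and $c''$ are polynomials in the Pontryagin classes. The equation $c_{\CP^{1}}=0$ says that $c$ is even in $x_{1}$, so $c''=0$. The equation $c_{\CP^{3}}=0$ and Proposition \ref{proposition: elliptic} then give $c=c_{\lambda}$ for some $\lambda\in R_{s}^{*}$.

By multiplicativity, $c_{\HP^{2}}=c_{\lambda'}\in C_{n-4,s-2}$, where $\lambda'(q)=\lambda(\varepsilon q)$. Since $n-4\geq 2$, Proposition \ref{proposition: elliptic} gives $\lambda'=0$. Thus $\lambda$ is a multiple of evaluation at $(-\frac18,0)$, and $c$ is a multiple of $\Ah_{s}$. If also $c_{\CP^{2}}=0$, then in the same way $\lambda$ vanishes on the multiples of $\delta$. In that case $\lambda=0$ unless $s=0$.
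\end{proof}

\section{Modular Symbols}\label{section: symbols}

We now begin the proof of Theorem \ref{theorem: four term}. We may assume that $f$ is homogeneous, of odd degree $k$. We call a polynomial of degree $k$ that satisfies the hypotheses of the theorem a \emph{solution}.

\begin{lemma}\label{lemma: divisible}
Every solution is divisible by $xyz(x^{2}-y^{2})(x^{2}-z^{2})(y^{2}-z^{2})$.
\end{lemma}

\begin{proof}
Put $(u_{0},\dots,u_{3})=(0,0,x,x+z)$ in (\ref{equation: four term}). Two terms vanish, and the other two give $f(x,x,z)=f(x+z,x+z,z)$. A periodic polynomial is constant, so $f(x,x,z)=f(0,0,z)=0$. The lemma follows from the symmetries of $f$.
\end{proof}

From now on we may therefore assume that $k\geq 9$.

\subsection{The symbol of a solution}

Let $x,y,z$ be the coordinates on $\Z^{3}$, and put $t=x+y+z$. A vector is \emph{odd} if $t$ takes an odd value on it. A rational line or plane is \emph{odd} if it contains an odd vector, and \emph{even} otherwise. Let
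$$
\Gamma=\{\gamma\in\SL_{3}(\Z)\;:\;t\circ\gamma\equiv t \bmod 2\}.
$$
Let $V$ be the space of complex homogeneous polynomials of degree $k$ in $x,y,z$, with the action $\gamma q=q\circ\gamma^{-1}$. Every primitive odd vector is part of a basis of odd vectors, so $\Gamma$ is transitive on odd lines.

\begin{defn}
Let $C^{i}$ be the $\Gamma$-module of alternating $V$-valued functions on $(i+1)$-tuples of odd lines, with the usual differential $\partial$. The space $\mathbb{M}$ of \emph{symbols} consists of the $\Gamma$-invariant cocycles in $C^{2}$ that vanish on coplanar triples.
\end{defn}

\begin{proposition}\label{proposition: symbols}
The map $\Phi\mapsto\Phi(e_{1},e_{2},e_{3})$ takes $\mathbb{M}$ onto the space of solutions.
\end{proposition}

\begin{proof}
Let $\Phi\in\mathbb{M}$ and $f=\Phi(e_{1},e_{2},e_{3})$. The signed permutation matrices of determinant one lie in $\Gamma$. Since $k$ is odd, invariance under them says that $f$ is symmetric and odd in each variable. For every basis $v_{1},v_{2},v_{3}$ of odd vectors, with dual basis $v_{i}^{*}$, invariance then gives
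\begin{equation}\label{equation: symbol}
\Phi(v_{1},v_{2},v_{3})=\det(v_{1},v_{2},v_{3})\,f(v_{1}^{*},v_{2}^{*},v_{3}^{*}).
\end{equation}
Put $v_{0}=-v_{1}-v_{2}-v_{3}$, which is again odd. In the basis that omits $v_{i}$, the point $\sum u_{j}v_{j}$ has coordinates $u_{j}-u_{i}$. The determinant of that basis is $(-1)^{i}\det(v_{1},v_{2},v_{3})$. Hence $\partial\Phi(v_{0},\dots,v_{3})=0$ is precisely equation (\ref{equation: four term}), and $f$ is a solution.

Conversely, let $f$ be a solution. To extend (\ref{equation: symbol}) to all triples we use the Voronoi complex $\mathcal{V}$; see \cite[Chapter II]{AMRT 10}. This is a triangulation of the projectivized convex hull of the tensors $v\otimes v$, $v\in\Z^{3}$. Its vertices are the rational lines. Its maximal simplices are given by the six pairs of roots $\pm(\epsilon_{i}-\epsilon_{j})$, for all identifications of $\Z^{3}$ with the root lattice $A_{3}$. The convex hull of finitely many rational points lies in a finite subcomplex.

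Let $\cY$ and $\cY'$ be the full subcomplexes on the odd and on the even vertices. In a maximal simplex, $t \bmod 2$ splits the four indices into two nonempty sets, and the odd roots are those that join the two sets. So the odd roots either form a basis, or form a quadruple $v_{0},\dots,v_{3}$ as above. It follows that (\ref{equation: symbol}) defines a $\Gamma$-invariant simplicial $2$-cocycle on $\cY$.

The even roots of a maximal simplex span a direct summand of rank two. Hence $\cY'$ contains no positive definite tensor. Straight segments to a positive definite rational point therefore contract any finite subcomplex of $\cY$ inside $\mathcal{V}\setminus\cY'$. Since $\mathcal{V}\setminus\cY'$ deformation retracts onto $\cY$, the complex $\cY$ is contractible.

Let $U$ be an odd plane, and let $\cY_{U}\subset\cY$ be the full subcomplex on the lines in $U$. The tensors supported on $U$ form a convex subcomplex of $\mathcal{V}$, and each of its simplices has at most one even vertex. The same argument shows that $\cY_{U}$ is contractible. It has dimension one, so it is a tree.

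For distinct odd lines $\ell,\ell'$ let $[\ell,\ell']$ be the path from $\ell$ to $\ell'$ in the tree $\cY_{\ell+\ell'}$, and put $[\ell,\ell]=0$. Define $\Phi(\ell_{0},\ell_{1},\ell_{2})$ to be the value of the cocycle (\ref{equation: symbol}) on any $2$-chain of $\cY$ with boundary $[\ell_{0},\ell_{1}]+[\ell_{1},\ell_{2}]+[\ell_{2},\ell_{0}]$. Since $H_{1}(\cY)=H_{2}(\cY)=0$, this is a well defined invariant cocycle. For coplanar lines the boundary is a cycle in a tree and hence zero. So $\Phi\in\mathbb{M}$, and $\Phi(e_{1},e_{2},e_{3})=f$.
\end{proof}

\subsection{The cohomology class of a symbol}

Let $Z^{i}\subset C^{i}$ be the cocycles. The complex $C^{*}$ is a resolution of $V$, so there are connecting maps
$$
H^{0}(\Gamma;Z^{2})\longrightarrow H^{1}(\Gamma;Z^{1})\longrightarrow H^{2}(\Gamma;V).
$$
We denote the image of $\Phi\in\mathbb{M}$ by $\xi(\Phi)$. For any odd line $\ell$ it is represented, up to sign, by the homogeneous cocycle $\Phi(\gamma_{0}\ell,\gamma_{1}\ell,\gamma_{2}\ell)$. Choosing $\ell$ inside a given odd plane, we see that
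\begin{equation}\label{equation: odd planes}
\xi(\Phi)\text{ restricts to zero on the stabilizer of every odd plane.}
\end{equation}

We will use the following computation twice. Let $\mathfrak{n}=\operatorname{Hom}(\R^{3}/\R e_{1},\R e_{1})$, and let $N$ be a lattice in the corresponding unipotent group. Its cohomology with coefficients in $V$ is that of $\mathfrak{n}$.

\begin{lemma}\label{lemma: koszul}
We have $V^{N}=\C[y,z]_{k}$. The map $\mathfrak{n}^{*}\otimes V^{N}\to H^{1}(N;V)$ is onto, and $H^{1}(N;V)\cong\C[y,z]_{k+1}$ as a representation of $\SL_{2}$.
\end{lemma}

\begin{proof}
The cohomology is computed by the Koszul complex $V\to V^{2}\to V$ of the operators $y\partial_{x}$ and $z\partial_{x}$. Here $H^{0}=\C[y,z]_{k}$ and $H^{2}=\C x^{k}$, so $\dim H^{1}=k+2$. A pair $(q_{1},q_{2})$ of elements of $V^{N}$ is a cocycle. It is a coboundary exactly when $zq_{1}-yq_{2}=0$. Such pairs thus give a copy of $\C[y,z]_{k+1}$ in $H^{1}$, which has the full dimension.
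\end{proof}

\begin{proposition}\label{proposition: injective}
If $\xi(\Phi)=0$, then $\Phi(e_{1},e_{2},e_{3})=0$.
\end{proposition}

\begin{proof}
By Shapiro's lemma $H^{1}(\Gamma;C^{0})=H^{1}(\Gamma_{1};V)$, where $\Gamma_{1}$ is the stabilizer of the line through $e_{1}$. This group is an extension of a finite index subgroup $\overline{\Gamma}\subset\GL_{2}(\Z)$ by a lattice $N$ as above. The matrix $\operatorname{diag}(1,-1,-1)$ gives a central element of $\overline{\Gamma}$ that acts by $-1$ on $V^{N}$, so $H^{1}(\overline{\Gamma};V^{N})=0$. By Lemma \ref{lemma: koszul}, $H^{1}(N;V)$ has no $\overline{\Gamma}$-invariants. Hence $H^{1}(\Gamma;C^{0})=0$, and the second connecting map is injective.

It follows that $\Phi=\partial\Psi$ for an invariant $\Psi\in C^{1}$. The polynomial $\Psi(e_{1},e_{2})$ is fixed by the substitutions $x\mapsto x+2z$ and $y\mapsto y+2z$, so it is a multiple of $z^{k}$. The other two edges are treated in the same way. So $\Phi(e_{1},e_{2},e_{3})$ is a linear combination of $x^{k}$, $y^{k}$ and $z^{k}$. It is odd in each variable, and so it is zero.
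\end{proof}

\subsection{Proof of Theorem \ref{theorem: four term}}

Two further results are needed. We prove the first in Section \ref{section: periods} and the second in Appendix \ref{section: bochner}.

\begin{proposition}\label{proposition: even planes}
For every $\Phi\in\mathbb{M}$, the class $\xi(\Phi)$ restricts to zero on the stabilizer of every even plane.
\end{proposition}

\begin{theorem}\label{theorem: bochner}
A class in $H^{2}(\Gamma;V)$ that restricts to zero on the stabilizer of every rational plane is zero.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem: four term}, assuming Proposition \ref{proposition: even planes} and Theorem \ref{theorem: bochner}]
By Proposition \ref{proposition: symbols}, a solution has the form $f=\Phi(e_{1},e_{2},e_{3})$ with $\Phi\in\mathbb{M}$. By (\ref{equation: odd planes}) and Proposition \ref{proposition: even planes}, Theorem \ref{theorem: bochner} applies to $\xi(\Phi)$. So $\xi(\Phi)=0$, and Proposition \ref{proposition: injective} gives $f=0$.
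\end{proof}

\section{Period Polynomials}\label{section: periods}

In this section we prove Proposition \ref{proposition: even planes}. The group $\Gamma$ is transitive on even planes, so we only have to consider the plane $t=0$. Its stabilizer contains, with index two, the group
$$
\mathsf{A}=\{\gamma\in\SL_{3}(\Z)\;:\;t\circ\gamma=t\}=\SL_{2}(\Z)\ltimes\Z^{2}.
$$
It suffices to show that $\xi(\Phi)|_{\mathsf{A}}=0$.

\subsection{The cusp form of a symbol}

We use $(x,y,t)$ as coordinates. The group $\mathsf{A}$ acts by affine maps on the plane $t=1$. The lattice points of this plane are odd vectors, and $e_{3},e_{1},e_{2}$ are the points $(0,0),(1,0),(0,1)$. Let $\cO=\C[x,y]$, with homogeneous parts $\cO_{i}$. Restriction to $t=1$ identifies $V$ with $\cO_{\leq k}$.

The translation group $\Z^{2}$ has no higher cohomology with coefficients in $\cO$. Hence $H^{0}(\Z^{2};V)=\C$ and $H^{1}(\Z^{2};V)=(\cO/\cO_{\leq k})^{\Z^{2}}=\cO_{k+1}$. The group $H^{2}(\Z^{2};V)$ is the module of coinvariants $\cO_{k}$, which has no $\SL_{2}(\Z)$-invariants. So every class in $H^{2}(\mathsf{A};V)$ restricts to zero on $\Z^{2}$. The Hochschild--Serre spectral sequence gives
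\begin{equation}\label{equation: HS}
H^{2}(\mathsf{A};V)\;\cong\;H^{1}(\SL_{2}(\Z);\cO_{k+1}).
\end{equation}

Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For a cusp form $\phi$ of weight $k+3$ for $\SL_{2}(\Z)$, let $\psi_{\phi}$ be the part that is odd in $y$ of
$$
R_{\phi}(x,y)=\int_{0}^{i\infty}\phi(\tau)\,(x-\tau y)^{k+1}\,d\tau .
$$
We use the Eichler--Shimura theorem in the following form \cite[Section 1]{KZ 84}. Consider the cocycles $\beta\colon\SL_{2}(\Z)\to\cO_{k+1}$ such that $\beta_{T}=0$ and $\beta_{S}$ is odd in $y$. The rule $\beta_{S}=\psi_{\phi}$ is a bijection between these cocycles and the cusp forms. It embeds the cusp forms in the right-hand side of (\ref{equation: HS}), compatibly with the Hecke operators $T_{p}$.

\begin{lemma}\label{lemma: cusp form}
Let $\Phi\in\mathbb{M}$. Under (\ref{equation: HS}), the class $\xi(\Phi)|_{\mathsf{A}}$ is the class of a cusp form $\phi$. The polynomial $\psi=\psi_{\phi}$ satisfies
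\begin{equation}\label{equation: functional}
\psi_{y}(2,1)-\psi_{y}(1,1)=(2^{k}-2)\,\psi_{y}(1,0),
\end{equation}
where $\psi_{y}$ denotes the partial derivative.
\end{lemma}

\begin{proof}
Restrict $\Phi$ to triples of lattice points of the plane $t=1$. Translation invariant cochains on these points compute $H^{*}(\Z^{2};V)$. So $\Phi=\partial\Psi$ for a translation invariant $V$-valued $1$-cochain $\Psi$. For $\gamma\in\SL_{2}(\Z)$ the difference $\gamma\Psi-\Psi$ is a cocycle. It thus has the form
\begin{equation}\label{equation: one cocycle}
(a,b)\longmapsto q(\,\cdot-b)-q(\,\cdot-a)
\end{equation}
for some $q\in\cO_{\leq k+1}$. Let $\beta_{\gamma}\in\cO_{k+1}$ be the top part of $q$. Up to a universal sign, which we absorb into (\ref{equation: HS}), the cocycle $\beta$ represents $\xi(\Phi)|_{\mathsf{A}}$. Adding a cocycle (\ref{equation: one cocycle}) to $\Psi$ changes $\beta$ by the coboundary of the top part of $q$.

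The part of degree $k$ of $\Psi(a,b)$ depends only on $b-a$; call it $g(b-a)$. Writing $D_{a}$ for the derivative in the direction $a$, we have
\begin{equation}\label{equation: top part}
\gamma\cdot g(\gamma^{-1}a)-g(a)=-D_{a}\beta_{\gamma}.
\end{equation}

We now normalize $\Psi$. First arrange that $g(1,0)=0$. Then (\ref{equation: top part}) shows that $\beta_{T}$ is a multiple of $y^{k+1}=(1-T)(xy^{k})$. After a second change we may therefore assume that $\beta_{T}=0$. Next, the element $(x,y,t)\mapsto(-x,y,-t)$ of $\Gamma$ acts on our lines by $(x,y)\mapsto(x,-y)$ and on $V$ by $q\mapsto-q(x,-y)$. It conjugates $T$ to $T^{-1}$ and $S$ to $-S$, and $\beta_{-1}=0$. Averaging $\Psi$ with its image under this element keeps $\beta_{T}=0$ and makes $\psi=\beta_{S}$ odd in $y$. This proves the first assertion.

By (\ref{equation: top part}), the polynomial $g(1,0)$ is now fixed by $T$, so $g(1,0)=\lambda y^{k}$ for some $\lambda\in\C$. Taking $\gamma=S$ and then $\gamma=T^{-1}$ in (\ref{equation: top part}) gives
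$$
g(0,1)=h(x,y),\qquad g(-1,1)=h(x+y,y),\qquad\text{where } h=\psi_{y}-\lambda x^{k}.
$$
Let $f=\Phi(e_{1},e_{2},e_{3})=\partial\Psi(e_{3},e_{1},e_{2})$. Comparing parts of degree $k$ on the plane $t=1$, we obtain
$$
f(x,y,-x-y)=\lambda y^{k}+h(x+y,y)-h(x,y).
$$
By Lemma \ref{lemma: divisible} the left-hand side is divisible by $y^{2}(x-y)$. The coefficient of $x^{k-1}y$ on the right is $k(\psi_{y}(1,0)-\lambda)$, so $\lambda=\psi_{y}(1,0)$. Setting $x=y=1$ now gives (\ref{equation: functional}).
\end{proof}

\subsection{Hecke operators}

Equation (\ref{equation: functional}) is a single linear condition. The next lemma lets us apply it to an eigenform.

\begin{lemma}\label{lemma: hecke}
The space of cusp forms that arise from elements of $\mathbb{M}$ is stable under $T_{p}$ for every odd prime $p$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of integer matrices $\alpha$ with $\det\alpha=p$ and $t\circ\alpha\equiv t\bmod 2$. These matrices permute the odd lines. The formula
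$$
(\mathbf{T}\Phi)(\ell_{0},\ell_{1},\ell_{2})=\sum_{\alpha\in\Gamma\backslash\Sigma}\Phi(\alpha\ell_{0},\alpha\ell_{1},\alpha\ell_{2})\circ\alpha
$$
defines an endomorphism of $\mathbb{M}$. Hecke operators commute with connecting maps, so $\xi$ intertwines $\mathbf{T}$ with the corresponding Hecke operator on $H^{2}(\Gamma;V)$.

By the Hermite normal form, $\Gamma\backslash\Sigma$ has the following representatives. First, there are the $p+1$ maps $(v,t)\mapsto(\alpha'v,t)$, where $v=(x,y)$ and $\alpha'$ runs through the usual representatives for $T_{p}$. Second, there are the $p^{2}$ maps $(v,t)\mapsto(v+ta,pt)$ with $a\in\{0,\dots,p-1\}^{2}$. These two families also represent the cosets of $\mathsf{A}$ in $\mathsf{A}\operatorname{diag}(1,p,1)\mathsf{A}$ and in $\mathsf{A}\operatorname{diag}(1,1,p)\mathsf{A}$. Restriction to $\mathsf{A}$ therefore takes $\mathbf{T}$ to the sum of the operators of these two double cosets.

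Under (\ref{equation: HS}) the first operator is $T_{p}$. Indeed, it replaces the cochain $\Psi$ of the previous proof by the sum of its pullbacks along the $\alpha'$. The second operator is a composite of a conjugation and a transfer, both covering the identity of $\SL_{2}(\Z)$. So it is induced by an endomorphism of the irreducible module $H^{1}(\Z^{2};V)=\cO_{k+1}$, and it is a scalar. Thus the image of $\mathbb{M}$ is stable under $T_{p}$ plus a scalar, and hence under $T_{p}$.
\end{proof}

The final computation is the case $p=2$ of Manin's expression for Hecke eigenvalues in terms of periods \cite{M 73}.

\begin{proof}[Proof of Proposition \ref{proposition: even planes}]
Suppose that the space in Lemma \ref{lemma: hecke} is nonzero. By multiplicity one it contains a normalized eigenform $\phi=\sum a_{n}e^{2\pi in\tau}$ of all the Hecke operators. Let $R=R_{\phi}$. Splitting the path from $0$ to $i\infty$ at the cusp $-1$ gives
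$$
R(x,y)=R(x,x+y)+R(x+y,y).
$$
Next, integrate $a_{2}\phi(\tau)=2^{k+2}\phi(2\tau)+\frac12\phi(\frac{\tau}{2})+\frac12\phi(\frac{\tau+1}{2})$ against $(x-\tau y)^{k+1}$. In the last term, split the resulting path from $\frac12$ to $i\infty$ at the cusp $0$. This gives
$$
a_{2}R(x,y)=R(2x,y)+R(x,2y)+R(x+y,2y)+R(2x,x+y).
$$
The $a_{n}$ are real, so $\psi=\psi_{\phi}$ is the real part of $R$, and both identities hold for $\psi$.

Put $r=\psi_{y}(1,0)$. Differentiate both identities with respect to $y$ at $(1,0)$, using $\psi(x,0)=0$. The result is
$$
\psi_{y}(1,1)=0,\qquad\psi_{y}(2,1)=(a_{2}-2^{k}-4)\,r .
$$
Equation (\ref{equation: functional}) becomes
$$
(a_{2}-2^{k+1}-2)\,r=0 .
$$
The number $r$ is a nonzero multiple of $L(\phi,2)$. By the functional equation it is a nonzero multiple of $L(\phi,k+1)$. The Euler product converges absolutely at $k+1$, so $r\neq 0$. Hence $a_{2}=2^{k+1}+2$. This contradicts Deligne's bound $|a_{2}|\leq 2^{k/2+2}$.

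So the cusp form of every $\Phi\in\mathbb{M}$ is zero. By Lemma \ref{lemma: cusp form}, $\xi(\Phi)|_{\mathsf{A}}=0$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{theorem: bochner}}\label{section: bochner}

Let $\Gamma'\subset\Gamma$ be the principal congruence subgroup of level $4$, and let $\mathcal{X}=\Gamma'\backslash\SL_{3}(\R)/SO(3)$. The restriction $H^{2}(\Gamma;V)\to H^{2}(\Gamma';V)=H^{2}(\mathcal{X};V)$ is injective. A point of the symmetric space is an inner product of determinant one on $\R^{3}$. It induces an inner product on $V$, and in this way the flat bundle with fibre $V$ acquires a metric. Theorem \ref{theorem: bochner} follows from the two lemmas below.

\begin{lemma}
Every smooth, closed, square integrable $V$-valued $2$-form on $\mathcal{X}$ is exact.
\end{lemma}

\begin{proof}
Write $\mathfrak{sl}_{3}(\R)=\mathfrak{so}(3)\oplus\mathfrak{p}$. Choose bases $X_{i}$ of $\mathfrak{p}$ and $Y_{a}$ of $\mathfrak{so}(3)$ that are orthonormal for the form $\operatorname{tr}(AB^{T})$. The formula of Matsushima and Murakami \cite{MM 63} (see also \cite[II.2]{BW 00}) writes the Laplacian on $V$-valued $2$-forms as the sum of a nonnegative operator and the endomorphism
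$$
H=\sum_{i}1\otimes X_{i}^{2}+\sum_{a}Y_{a}\otimes Y_{a}
$$
of $\Lambda^{2}\mathfrak{p}\otimes V$.

The Casimir element $\sum X_{i}^{2}-\sum Y_{a}^{2}$ acts on $V$ by $\frac23k^{2}+2k$. The element $-\sum Y_{a}^{2}$ acts by $\frac12l(l+1)$ on the representation of $SO(3)$ of spin $l$. Only spins $l\leq k$ occur in $V$, so the first sum in $H$ is at least $\frac16k^{2}+\frac32k$. On the tensor product of spins $l'$ and $l$, the least eigenvalue of the second sum is $-\frac12ll'$. The spins in $\Lambda^{2}\mathfrak{p}$ are $1$ and $3$, so the second sum is at least $-\frac32k$. Therefore $H\geq\frac16k^{2}$.

Since $\mathcal{X}$ is complete, the Laplacian is essentially self-adjoint, and we have shown that it is invertible on square integrable $2$-forms. Let $\omega$ be as in the statement and write $\omega=dd^{*}\eta+d^{*}d\eta$, with $\eta$ smooth. The second term is closed and lies in the range of $d^{*}$, so it vanishes.
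\end{proof}

\begin{lemma}
Suppose that $\xi\in H^{2}(\mathcal{X};V)$ restricts to zero on the stabilizer of every rational plane. Then $\xi$ is represented by a smooth, closed, square integrable form.
\end{lemma}

\begin{proof}
The Borel--Serre compactification of $\mathcal{X}$ \cite{BS 73} has one face for each $\Gamma'$-orbit of rational lines, planes and full flags. The closures of the faces of planes are disjoint, and they are classifying spaces of the corresponding stabilizers. Removing them leaves a manifold with boundary $\mathcal{X}^{\circ}$, whose boundary consists of the open faces $e(\ell)$ of lines. By hypothesis, $\xi$ lifts to $H^{2}_{c}(\mathcal{X}^{\circ};V)$.

Fix a line $\ell$, and use the notation of Lemma \ref{lemma: koszul} with $\ell$ in place of $\R e_{1}$. The face $e(\ell)$ is a flat bundle of tori $\mathfrak{n}/N$ over a noncompact modular curve $\mathcal{S}$. We have $H^{0}_{c}(\mathcal{S};H^{2}(N;V))=0$. Also $H^{2}_{c}(\mathcal{S};V^{N})=0$, because $V^{N}$ is a nontrivial irreducible representation. The Leray spectral sequence gives
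$$
H^{2}_{c}(e(\ell);V)=H^{1}_{c}\big(\mathcal{S};H^{1}(N;V)\big).
$$
By Lemma \ref{lemma: koszul}, $H^{1}(N;V)$ is a direct summand of $\mathfrak{n}^{*}\otimes V^{N}$. So every class on the face is represented by a compactly supported closed $2$-form $\omega_{\ell}$ that takes values in $V^{N}$ and has degree one along the tori.

The geodesic action provides a collar of $e(\ell)$ over each compact subset. We may represent the lift of $\xi$ by a compactly supported closed form $\omega$ on $\mathcal{X}^{\circ}$ that, near each face, is the pullback of such an $\omega_{\ell}$ along the collar. It remains to estimate $\omega$ there.

At time $r$ the geodesic action multiplies lengths in $\ell$ by $e^{-2r}$ and lengths in $\R^{3}/\ell$ by $e^{r}$. Lengths in the tori are multiplied by $e^{-3r}$, and the metric on $\mathcal{S}$ does not change. Elements of $V^{N}$ are polynomials of degree $k$ on $\R^{3}/\ell$, so their norms are multiplied by $e^{-kr}$. Thus $|\omega|^{2}=O(e^{6r-2kr})$, while the volume element is $O(e^{-6r})\,dr$. Since $\int^{\infty}e^{-2kr}dr$ is finite, $\omega$ is square integrable.
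\end{proof}

\end{document}
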